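\documentclass[twoside]{article}
\usepackage{amsfonts,amsthm,amsmath,amssymb}

\title{\bf On the convergence of Stokes' series for waves on deep water}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}
\newcommand{\eps}{\varepsilon}
\newcommand{\bdr}{\mathbb{R}}
\newcommand{\mca}{\mathcal A}
\newcommand{\mcb}{\mathcal B}
\newcommand{\mcc}{\mathcal C}
\newcommand{\mch}{\mathcal H}
\newcommand{\mck}{\mathcal K}
\newcommand{\mcm}{\mathcal M}
\newcommand{\mcu}{\mathcal U}
\newcommand{\mcv}{\mathcal V}
\newcommand{\mcw}{\mathcal W}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}
\maketitle

\begin{abstract}
We prove that all the coefficients are positive in Stokes' expansion of a
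periodic gravity wave on deep water in powers of its first Fourier
coefficient. We then show that the series converges up to and including the
largest value which that Fourier coefficient takes on the branch of Stokes
waves, and no further. This value is attained at a smooth wave, which is not
the highest one, and is a square-root branch point of the sum. This
establishes, for infinite depth, the behaviour found numerically by Schwartz
in 1974.
\end{abstract}

\section{Introduction}

This article is concerned with the power series by which Stokes \cite{S}
represented, in 1880, periodic gravity waves of permanent form on deep water.
The series has been known for a century to converge for waves of small
amplitude. Our purpose is to determine exactly for which waves it converges.

The setting is that of a steady two-dimensional irrotational flow of infinite
depth, beneath a symmetric periodic free surface on which the pressure is
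constant. Units are chosen so that the acceleration of gravity is $1$ and the
wavelength is $2\pi$, and the speed of the wave is denoted by $c$. One period
of the flow is the image of the punctured unit disc under a map
\[
X+iY=i\log z+iL(z),\qquad L(z)=\sum_{n\ge1}a_nz^n,
\]
with real coefficients $a_n$. Let
\[
f(z):=1+zL'(z)=\sum_{n\ge0}A_nz^n,\qquad A_0=1,\quad A_n=na_n\quad(n\ge1).
\]
The speed of the fluid relative to the wave is $c/|f|$. By a \emph{Stokes
wave} we mean a pair $(K,f)$, with $K\in\bdr$ and $\sum|A_n|<\infty$, such
that for some $c>0$
\begin{subequations}\label{pb}
\begin{align}
&(K-2\Re L)|f|^2=c^2\quad\text{for }|z|=1,\label{p1}\\
&\Re f>0\quad\text{for }|z|\le1,\label{p2}\\
&\Im f(e^{i\xi})>0\quad\text{for }0<\xi<\pi.\label{p3}
\end{align}
\end{subequations}
Here (\ref{p1}) is Bernoulli's condition, (\ref{p2}) says that the surface is
a graph, and (\ref{p3}) that it is monotone between crest and trough. Such a
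wave has no stagnation points, and by Lewy's theorem \cite{Le} $f$ is
holomorphic in a neighbourhood of the closed disc. The height of the wave is
$\mch:=2(a_1+a_3+a_5+\cdots)$.

Stokes took $b:=a_1$ as the parameter and sought solutions in the form
\be\label{ans}
a_n=b^n\alpha_n(\eps),\qquad K=K(\eps),\qquad c^2=c^2(\eps),\qquad\eps:=b^2,
\ee
where $\alpha_1=1$ and $\alpha_n$, $K$, $c^2$ are power series. These are
uniquely determined, and begin with
\begin{gather*}
a_2=b^2+\tfrac12b^4+\tfrac{29}{12}b^6+\cdots,\qquad
a_3=\tfrac32b^3+\tfrac{19}{12}b^5+\cdots,\\
c^2=1+b^2+\tfrac72b^4+\tfrac{229}{12}b^6+\cdots.
\end{gather*}
Convergence for small $b$ goes back to Levi-Civita \cite{LC}. Later
convergence theorems, such as those of Nicholls and Reitich \cite{NR} and of
Berti, Maspero and Ventura \cite{BMV}, also concern small amplitudes. Large
waves were obtained by other means. Keady and Norbury \cite{KN} found a global
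continuum of Stokes waves, and Toland \cite{T78} showed that its closure
contains an `extreme wave', with stagnation points at its crests; see
\cite{T96} for a survey. These results give no information on the series.

It was long expected that the series would remain convergent all the way to
the extreme wave. In 1974 Schwartz \cite{Sch} computed it to high order and
found otherwise. According to his computations, $a_1$ passes through a maximum
before the extreme wave is reached, and the resulting square-root branch point
limits the convergence; see also \cite{SF}. To our knowledge this has not been
proved. The existence of a maximum of $a_1$ would not by itself settle the
matter, since the series might have complex singularities closer to the origin.

Here we prove Schwartz's conclusion in the case of infinite depth. Complex
singularities closer to the origin are excluded by the fact that every
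coefficient in (\ref{ans}) is positive. This is not visible in the usual
recursion, which contains terms of both signs. It becomes evident when $L$,
rather than $z$, is taken as the independent variable. The same formulation
shows that the first maximum of $a_1$ is its maximum over the whole branch.
Thus the series converges whenever the branch contains a wave with $a_1=b$,
and its sum is the lowest such wave.

We do not treat finite depth, nor expansions in other parameters such as the
wave height.

\section{The Main Results}

Let $\mcw$ be the Banach algebra of power series in $z$ with absolutely
summable coefficients. The set of Stokes waves is given the topology of
$\bdr\times\mcw$. We refer to
\be\label{list}
\alpha_n\ (n\ge2),\qquad K,\qquad c^2,\qquad\mch/b,
\ee
regarded as power series in $\eps$, as \emph{Stokes' series}.

Our first result is algebraic. Positivity properties of the Fourier
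coefficients of an individual wave are known from the work of Toland
\cite{T02} and of Plotnikov and Toland \cite{PT}. The statement here concerns
the Taylor coefficients of each Fourier coefficient as a function of $b$.

\begin{theorem}\label{tpos}
All the coefficients of each of the series (\ref{list}) are strictly positive.
\end{theorem}

Let $\eps_*$ be the radius of convergence of $K(\eps)$, and let
$b_*:=\eps_*^{1/2}$. The next result shows that the series still converge at
$b_*$, and that their sum there is not an extreme wave.

\begin{theorem}\label{treg}
We have $0<b_*\le1/e$, and Stokes' series converge absolutely for
$|b|\le b_*$. For every $b\in(0,b_*]$, the endpoint included, their sum
$(K_b,f_b)$ is a Stokes wave.
\end{theorem}

The following theorem identifies the obstruction to convergence beyond $b_*$.

\begin{theorem}\label{tfold}
In a neighbourhood of $(K_{b_*},f_{b_*})$ the Stokes waves form a
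real-analytic curve. Along this curve $a_1$ has a nondegenerate maximum at
$(K_{b_*},f_{b_*})$, while $c$, $\mch$ and all $a_n$ with $n\ge2$ have
strictly positive derivatives there. If $Z=\sum Z_k\eps^k$ is any of the
series (\ref{list}), then there exists $C_Z>0$ such that
\begin{gather*}
Z(\eps)=Z(\eps_*)-C_Z(1-\eps/\eps_*)^{1/2}+O(\eps_*-\eps)
\quad\text{as }\eps\uparrow\eps_*,\\
Z_k\sim\frac{C_Z}{2\sqrt\pi}\,\eps_*^{-k}k^{-3/2}\quad\text{as }k\to\infty.
\end{gather*}
In particular, each of Stokes' series diverges for $|b|>b_*$, and there exist
Stokes waves which are higher and faster than all those represented by the
series.
\end{theorem}

Let $\mcc$ be the connected component of the set of Stokes waves which
contains the waves $(K_b,f_b)$. It includes the continuum of \cite{KN}, and
hence waves which are arbitrarily close to stagnation. Our last result
characterizes $b_*$ in terms of $\mcc$.

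\begin{theorem}\label{tmax}
The maximum of $a_1$ over $\mcc$ is $b_*$, and it is attained only at
$(K_{b_*},f_{b_*})$. If a wave in $\mcc$ has $a_1=b$, then each of its
coefficients $a_n$, and its speed, are at least as large as those of
$(K_b,f_b)$. Its height is strictly larger, unless the two waves coincide.
\end{theorem}

\section{Proofs of the Main Results}

Inequalities between power series are understood coefficientwise. We use
without comment that an identity between series with nonnegative coefficients
may be evaluated, with values in $[0,\infty]$, at nonnegative values of the
variables. We also use Pringsheim's theorem, that the radius of convergence of
such a series in one variable is a singular point of its sum.

On the unit circle let $B:=K-L-\overline L$, and let $\Pi$ be the projection
onto strictly positive powers of $z$. For a Stokes wave
$Bf=c^2/\overline f$. Hence
\be\label{E}
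E(K,f):=\Pi[Bf]=0,\qquad c^2=K-\sum_{j\ge1}a_jA_j,
\ee
the last expression being the mean value of $Bf$. The equation $E=0$ is the
quadratic system of Longuet-Higgins \cite{LH},
\be\label{En}
KA_n=\sum_{j=1}^na_jA_{n-j}+\sum_{j\ge1}a_jA_{n+j},\qquad n\ge1.
\ee
We call a real pair $(K,f)\in\bdr\times\mcw$, with $f(0)=1$, a \emph{regular
solution} if (\ref{E}) holds with $c^2>0$ and $a_1>0$. In that case
$Bf=\overline g$ for some $g\in\mcw$ with $g(0)=c^2$. The function $gf$ is
real on the circle, so it equals $c^2$. Therefore $f$ is invertible in $\mcw$,
$B>0$, and (\ref{p1}) holds.

We now change variables. Put $x=bz$ and write $L=P(x)=\sum\alpha_nx^n$, so that
\[
f-1=xP'(x),\qquad P'(x)=\sum_{j\ge0}d_jx^j,\qquad d_j:=(j+1)\alpha_{j+1}.
\]
Our new unknown is the power series $h(p)=\sum_{m\ge0}h_mp^m$ defined by
\be\label{defh}
P=xe^{H(P)},\qquad H(p):=\int_0^ph.
\ee
By Lagrange's inversion formula, $n\alpha_n$ is the coefficient of $p^{n-1}$
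in $e^{nH(p)}$. Thus, for $n\ge2$, $\alpha_n$ is a polynomial in
$h_0,\dots,h_{n-2}$ with nonnegative coefficients, in which each of these
variables occurs. It contains the monomials
\be\label{mon}
\frac{n^{n-1}}{n!}h_0^{n-1}\qquad\text{and}\qquad\frac{h_{n-2}}{n-1},
\ee
and $h_{n-2}$ occurs in no other. Conversely, therefore, each $h_m$ is a
polynomial in $\alpha_2,\dots,\alpha_{m+2}$. Differentiation of (\ref{defh})
gives $P/(xP')=1-Ph(P)$, which may be written as
\be\label{Lf}
Lf=(f-1)\bigl[1-L(h(L)-1)\bigr].
\ee

Let $SF:=(F-F(0))/x$ for series in $x$, and $TF:=(F-F(0))/p$ for series in
$p$. By (\ref{defh}), $S[F(P)]=(e^HTF)(P)$. Define series $Q_j(p)$ by
\be\label{defQ}
S^jP'=P'\,Q_j(P),\qquad j\ge0,
\ee
so that $Q_j(0)=d_j$. Since $1/P'=e^{-H(P)}(1-Ph(P))$ and
$S(F_1F_2)=(SF_1)F_2+F_1(0)SF_2$, we obtain
\be\label{rec}
Q_0=1,\qquad Q_1=Te^H+h,\qquad Q_{j+1}=e^H\,TQ_j+d_jQ_1.
\ee
Hence \emph{every coefficient of every $Q_j$ is a polynomial in finitely many
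$h_m$ with nonnegative coefficients.} Let
\be\label{Phi}
\Phi(\eps,h):=1+\sum_{j\ge1}\eps^j\alpha_j\,TQ_j,\qquad
\mck(\eps,h):=1+\sum_{j\ge1}\eps^j\alpha_jd_j,
\ee
and let $\Phi_m$ be the coefficient of $p^m$ in $\Phi$. We have
\[
E=K(f-1)-Lf-\sum_{j\ge1}a_j\Pi[z^{-j}f],
\]
and
\[
a_j\Pi[z^{-j}f]=\eps^j\alpha_j\,xS^jP'=(f-1)\eps^j\alpha_jQ_j(L).
\]
Together with (\ref{Lf}), this gives the basic identity
\be\label{key}
E(K,f)=(f-1)\Bigl[K-\mck(\eps,h)+L\cdot\bigl(h-\Phi(\eps,h)\bigr)(L)\Bigr].
\ee
It holds for formal series in $\eps$. It also holds whenever $f\in\mcw$ and
$b\ne0$, the sums in (\ref{Phi}) then converging coefficientwise. In either
case, $E=0$ if and only if
\be\label{fix}
h=\Phi(\eps,h),\qquad K=\mck(\eps,h).
\ee
Finally, $d_j=(TQ_{j-1})(0)+2h_0d_{j-1}$ by (\ref{rec}). So, when (\ref{fix})
holds, (\ref{E}) gives
\be\label{c2}
c^2=1+\sum_{j\ge1}\eps^j\alpha_j\bigl[(TQ_{j-1})(0)+(2h_0-1)d_{j-1}\bigr].
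\ee
This is a series with nonnegative coefficients in
$\eps,h_0-1,h_1,h_2,\dots$.

\begin{proof}[Proof of Theorem \ref{tpos}]
Since $\Phi-1$ is divisible by $\eps$, the equation $h=\Phi(\eps,h)$ has a
unique solution $h(\eps)$ in formal power series. It agrees up to order
$\eps^k$ with the iterate $h^{(k)}$ defined by
\be\label{iter}
h^{(0)}=1,\qquad h^{(k+1)}=\Phi(\eps,h^{(k)}).
\ee
Hence $h(\eps)-1$ has nonnegative coefficients. Since
$(TQ_1)(0)=\frac12h_0^2+\frac32h_1$, we have $h_0\ge1+\frac12\eps h_0^2$, and
by induction all the coefficients of $h_0(\eps)$ are strictly positive. The
result now follows from (\ref{mon}), (\ref{Phi}) and (\ref{c2}).
\end{proof}

The remaining proofs need a functional setting for (\ref{fix}). For $R>0$ let
$\mcb_R$ be the Banach algebra of series $h$ with
$\|h\|:=\sum|h_m|R^m<\infty$, and let
\[
x_h:=Re^{-\|H\|},\qquad
\mcu_R:=\{(\eps,h)\in\mathbb C\times\mcb_R:\ R\|h\|<1,\ |\eps|<x_h^2\}.
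\]
If $h\ge0$, then by (\ref{rec}) the numbers $q_j:=Q_j(R)$ satisfy
\be\label{qj}
q_1=\frac1{x_h}-\frac1R+h(R),\qquad q_{j+1}=\frac{q_j-d_j}{x_h}+d_jq_1.
\ee
If also $R\|h\|<1$, then $q_1\le1/x_h$, and so $q_{j+1}\le q_j/x_h$. On
majorizing a general $h$ by $\sum|h_m|p^m$, we deduce that in $\mcu_R$
\be\label{maj}
|d_j|\le\|Q_j\|\le x_h^{-j},\qquad|A_n|\le x_h(|b|/x_h)^n\quad(n\ge1).
\ee
Thus the sums in (\ref{Phi}) converge geometrically, locally uniformly in
$\mcu_R$, and $\Phi:\mcu_R\to\mcb_R$ and $\mck$ are holomorphic. Likewise
$f\in\mcw$ depends holomorphically on $(b,h)$. We write $\Phi'$ for the
derivative of $\Phi$ with respect to $h$.

A regular solution will be called \emph{positive} if $h\ge0$. For such a
solution $h\ge1+\eps TQ_1$, so that $h_0>1$ and all $h_m$ are strictly
positive. By (\ref{Lf}), the series $1-1/f$ then has nonnegative coefficients.
Its value at $z=1$ is less than $1$, and hence $\Re f>1/2$ in the closed disc.
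The same argument applies to $1-1/P'=xQ_1(P)$. Therefore
\be\label{re}
\Re f>\tfrac12,\qquad\Re L'>\tfrac12b\qquad\text{for }|z|\le1.
\ee
By Lewy's theorem, $f$ is holomorphic in a neighbourhood of the closed disc.

\begin{lemma}\label{lloc}
Let $(K,f)$ be a positive solution, corresponding to $(\eps,h)$. Then there
exists $R$ such that $(\eps,h)\in\mcu_R$ and the following hold, with
$\Phi'=\Phi'(\eps,h)$.
\begin{itemize}
\item[(a)] There exist $\kappa<1$ and $N$ such that
$\|\Phi'p^m\|\le\kappa R^m$ for all $m\ge N$.
\item[(b)] Let $\Psi$ be either $\Phi'$ or its compression to the coefficients
with $m\ge1$. If $\sum_k\Psi^kp^m$ has finite coefficients for every monomial
$p^m$ in the domain of $\Psi$, then $I-\Psi$ is invertible.
\item[(c)] The real solutions of $\tilde h=\Phi(\tilde\eps,\tilde h)$ near
$(\eps,h)$ in $\bdr\times\mcb_R$ correspond homeomorphically to the regular
solutions near $(K,f)$. The kernel of the linearization of this equation at
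$(\eps,h)$, with respect to both variables, has the same dimension as the
kernel of $dE(K,f)$.
\item[(d)] All regular solutions sufficiently close to $(K,f)$ are positive.
\end{itemize}
\end{lemma}

\begin{proof}
Choose $r>1$ with $f(r)<\infty$, and let $R:=L(r)$. Evaluating (\ref{defh})
and the identity $P'\,Ph(P)+P/x=P'$ at $x=br$, we find that $x_h=br$ and
$Rh(R)<1$. Hence $(\eps,h)\in\mcu_R$.

(a) Since $\Phi'p^m\ge0$, the number $R^{-m}\|\Phi'p^m\|$ is the derivative of
\[
1+R^{-1}\sum_{j\ge1}\eps^j\alpha_j(q_j-d_j)
\]
in the direction of the unit vector $R^{-m}p^m$. Fix $j$ and let $m\to\infty$.
The derivatives of $\alpha_j$ and $d_0,\dots,d_j$ vanish for $m\ge j$, that of
$x_h$ is $O(1/m)$, and that of $h(R)$ is $1$. By (\ref{qj}) and induction, the
derivative of $q_j$ tends to $\sum_{i=1}^jd_{i-1}x_h^{i-j}$. By (\ref{maj})
and Cauchy's estimates we may pass to the limit in the sum over $j$, so that
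\[
\lim_{m\to\infty}R^{-m}\|\Phi'p^m\|
=\frac1{L(r)}\sum_{j\ge1}a_j\sum_{i=1}^jA_ir^{i-j}
\le\frac1{L(1)}\sum_{j\ge1}a_j\sum_{i=1}^jA_i.
\]
Summation of (\ref{En}) over $n\ge1$ gives
\[
\sum_{j\ge1}a_j\sum_{i=1}^jA_i=L(1)-B(1)(f(1)-1).
\]
Since $B(1)>0$ and $f(1)>1$, the limit is less than $1$.

(b) By (a), $\Psi$ is the sum of an operator of finite rank and one of norm at
most $\kappa$. So $I-\Psi$ is Fredholm of index zero. Each partial sum $v$ of
$\sum_k\Psi^kp^m$ satisfies $0\le v\le p^m+\Psi v$, whence
\[
(1-\kappa)\|v\|\le R^m+\|\Psi\|\sum_{l<N}v_lR^l.
\]
The right-hand side is bounded by hypothesis, so the series converges in norm
by monotone convergence. The range of $I-\Psi$ is closed and contains every
monomial in the domain. Hence $I-\Psi$ is onto, and therefore invertible.

(c) We work with real coefficients. Choose a space $\mcv$ of polynomials, of
finite dimension $n$, such that
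$\operatorname{Ran}(I-\Phi')+\mcv=\mcb_R$. Consider, with $u\in\mcv$, the sets
\begin{align*}
\mcm_1&:=\{(\tilde\eps,\tilde h,u):\ \tilde h-\Phi(\tilde\eps,\tilde h)=u\},\\
\mcm_2&:=\{(\tilde K,\tilde f,u):\
E(\tilde K,\tilde f)=(\tilde f-1)\tilde L\,u(\tilde L)\}.
\end{align*}
Near $(\eps,h,0)$, the set $\mcm_1$ is a manifold of dimension $n+1$. The
linearization at $(K,f,0)$ of the equation defining $\mcm_2$ is
\[
J(\delta K,\delta f,\delta u)=\Pi[B\,\delta f]
-\Pi[(\delta L+\overline{\delta L})f]+(f-1)\bigl(\delta K-L\,\delta u(L)\bigr),
\]
which acts from $\bdr\times z\mcw\times\mcv$ to $z\mcw$. Since
$B=c^2/(f\overline f)$, the first term defines an isomorphism of $z\mcw$, with
inverse $\psi\mapsto c^{-2}f\,\Pi[\overline f\psi]$. The map
$\delta f\mapsto\delta L$ is compact. Hence $J$ is Fredholm of index $n+1$.

The range of $J$ contains $f-1$. Moreover, any polynomial $\psi$ can be
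written as $(I-\Phi')\delta h-\delta u$ with $\delta u\in\mcv$, and
differentiation of (\ref{key}) then shows that the range contains
$(f-1)L\psi(L)$. By (\ref{re}), $\Re L'>0$ in a disc of radius greater than
$1$, so $L$ is univalent there. By Runge's theorem, applied to the inverse of
$L$, the polynomials in $L$ are dense in $\mcw$. Since $f-1=zL'$ and $L'$ is
invertible in $\mcw$, the range of $J$ is dense. So $J$ is onto, and near
$(K,f,0)$ the set $\mcm_2$ is also a manifold of dimension $n+1$.

By (\ref{key}), the map
$(\tilde\eps,\tilde h,u)\mapsto(\mck(\tilde\eps,\tilde h),\tilde f,u)$ takes
$\mcm_1$ into $\mcm_2$. It is an immersion, because $\tilde\eps$ and each
$\tilde h_m$ are smooth functions of finitely many coefficients of $\tilde f$.
It is therefore a local diffeomorphism. Restricting it to $u=0$, and its
derivative to $\delta u=0$, we obtain (c).

(d) Let $(\tilde\eps,\tilde h)$ be a real solution close to $(\eps,h)$. Write
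$\tilde h=h^+-h^-$, where $h^\pm\ge0$ are formed from the positive and
negative parts of the coefficients. Since $h_0,\dots,h_{N-1}>0$, the series
$h^-$ involves only the powers $m\ge N$. We have
\[
\tilde h=\Phi(\tilde\eps,h^+)-\int_0^1\Phi'(\tilde\eps,h^+-th^-)h^-\,dt,
\qquad\Phi(\tilde\eps,h^+)\ge0,
\]
and $\|h^+-th^--h\|\le\|\tilde h-h\|$. By (a) and the continuity of $\Phi'$,
it follows that $\|h^-\|\le\frac12(1+\kappa)\|h^-\|$, so $h^-=0$. In view of
(c), this proves (d).
\end{proof}

For a positive solution we write $f(e^{i\xi})=|f|e^{i\theta(\xi)}$, with
$|\theta|<\pi/2$, and $M(\xi):=c^2/|f|^3=B/|f|$. Since $dB/d\xi=2\Im f$,
Bernoulli's condition gives
\be\label{M}
M'=3\sin\theta,\qquad-\frac{d}{d\xi}\log|f|=\frac{\sin\theta}{M}.
\ee

\begin{lemma}\label{lmon}
The Stokes waves form an open and closed subset of the set of positive
solutions.
\end{lemma}

\begin{proof}
By (\ref{re}), only (\ref{p3}) is in question. From (\ref{M}) we get
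Nekrasov's equation
\[
\theta(\xi)=\frac1\pi\int_0^\pi
\log\left|\frac{\sin\frac12(\xi+t)}{\sin\frac12(\xi-t)}\right|
\frac{\sin\theta(t)}{M(t)}\,dt,
\]
in which the logarithm is at least $\frac12\log(1+\sin\xi\sin t)$ for
$\xi,t\in(0,\pi)$. Note that $\theta\not\equiv0$, as $b>0$. So if
$\theta\ge0$ on $[0,\pi]$, then $\theta(\xi)\ge C\sin\xi$ there for some
$C>0$. The first of these conditions is closed. The second is open, since by
Lemma \ref{lloc}(c) and (\ref{maj}) $\theta$ varies continuously in $C^1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{treg}]
The Implicit Function Theorem at $(0,1)\in\mcu_{1/2}$ shows that $\eps_*>0$.
Let $0<\eps<\eps_*$. Since $K(\eps)$ is finite, (\ref{Phi}) and (\ref{mon})
show that all $\alpha_n(\eps)$ and $h_m(\eps)$ are finite, and (\ref{En})
holds.

Let $\gamma_n:=A_{n+1}/b=b^nd_n>0$. By (\ref{defQ}),
$\gamma_{m+n}\ge\gamma_m\gamma_n$. If some $\gamma_n$ exceeded $1$, the
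sequence would grow exponentially. This is impossible, because
\[
K-1=\sum_{j\ge1}a_j\gamma_j=b\sum_{j\ge1}\gamma_{j-1}\gamma_j/j.
\]
Hence $\gamma_n\le1$ for all $n$, and $K\le1+\sum a_j$. Also, (\ref{mon})
gives $n^nb^{n-1}\le n!$ for all $n$, so that $b\le1/e$. Next, divide
(\ref{En}) by $A_n$ and sum over $1\le n\le l$, to get
\[
lK\ge\sum_{j<l}a_j\sum_{n=1}^{l-j}
\Bigl(\frac{A_n}{A_{n+j}}+\frac{A_{n+j}}{A_n}\Bigr)\ge2\sum_{j<l}(l-j)a_j.
\]
Letting $l\to\infty$ gives $2\sum a_j\le K$. Therefore
\be\label{bds}
1\le c^2\le K\le2,\qquad\sum_{j\ge1}a_j\le1,\qquad A_n\le b\quad(n\ge1).
\ee
By monotone convergence, the series converge and (\ref{bds}) holds also for
$b=b_*$.

For $b<b_*$ and $n\ge1$ we have $A_n(b)\le b_*(b/b_*)^n$. So the sums
$(K_b,f_b)$, $0<b<b_*$, form an analytic curve of positive solutions. For
small $b$, $f_b=1+bz+O(b^2)$ uniformly for $|z|\le2$, so that (\ref{p3})
holds. By Lemma \ref{lmon}, all these solutions are Stokes waves. It remains
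to prove that
\be\label{goal}
f_b(1)\ \text{ is bounded as }b\uparrow b_*.
\ee
For then $f_b\to f_{b_*}$ in $\mcw$, and Lemma \ref{lmon} applies again.

To prove (\ref{goal}) we use two ideas of Plotnikov \cite{P}: his
transformation of the linearized problem, and his observation that the Morse
index becomes unbounded as stagnation is approached (see also
\cite{BDT,Sh}). We give the details in the form needed here. Let
\[
\rho:=\frac{\cos\theta}{M}-\theta',\qquad\mca_b:=|D|-\rho,
\]
where $|D|\cos n\xi=n\cos n\xi$ and $\mca_b$ acts on even $2\pi$-periodic
functions. This operator is self-adjoint and bounded below, it has compact
resolvent, and its eigenvalues depend continuously on $b\in(0,b_*)$.

We first show that $\mca_b$ is injective for $0<b<b_*$. The derivative
$\dot h:=dh/d\eps$ has finite nonnegative coefficients and satisfies
$\dot h=\Phi_\eps+\Phi'\dot h$. Hence $\sum_k(\Phi')^k\Phi_\eps\le\dot h$. All
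the coefficients of $\Phi_\eps\ge TQ_1$ are strictly positive, so $I-\Phi'$ is
invertible by Lemma \ref{lloc}(b). By Lemma \ref{lloc}(c), the kernel of
$dE(K_b,f_b)$ is spanned by the tangent to the curve. By Theorem \ref{tpos},
the mean value $c^2$ of $Bf$ has a nonzero derivative in this direction.

Suppose that $\mca_bu=0$, with $u$ real. Then $u$ is smooth, and $u=\Re F$ on
the circle for a holomorphic function $F$ with real coefficients. Put
\[
\Lambda:=fF,\qquad\delta L:=\Lambda-\Lambda(0),\qquad\delta K:=-2\Lambda(0),
\]
so that $\delta f=z\Lambda'$ and $\delta B=-2\Re\Lambda$. By (\ref{M}),
$zf'/f-f/B=-\rho$ on the circle. Hence
\[
\frac{\delta B}{B}+2\Re\frac{\delta f}{f}=2\Re(zF'-\rho F)=2\mca_bu=0.
\]
It follows that $\delta(Bf)=-c^2\,\overline{\delta f/f^2}$, which contains
only strictly negative powers of $z$. Thus $(\delta K,\delta f)$ lies in the
kernel of $dE$, and the corresponding variation of the mean of $Bf$ is zero.
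So $(\delta K,\delta f)=0$, and $u=0$. We conclude that the number of negative
eigenvalues of $\mca_b$ is finite and independent of $b\in(0,b_*)$.

Next, observe that $\rho\ge0$. Indeed, the pressure
\[
\tfrac12K-\log|z|-\Re L-\tfrac12c^2|f|^{-2}
\]
is superharmonic in the punctured disc, vanishes on the circle and tends to
$+\infty$ at the origin. By the Maximum Principle it is nonnegative. Hence its
outward normal derivative on the circle, which equals $-B\rho$, is
nonpositive.

Since $\theta=\Im\log f$ and $f(0)=1$, we have for $0<r<1$
\[
\log\frac{1+r}{(1-r)f_b(r)}=\frac2\pi\int_0^\pi\Bigl(\frac\pi2-\theta\Bigr)
\frac{r\sin\xi}{|1-re^{i\xi}|^2}\,d\xi.
\]
Here $0\le\frac\pi2-\theta\le\frac\pi2\cos\theta$. For $r=1-\delta$, the last
fraction is at most $\min\{\xi/\delta^2,1/\xi\}$. Therefore, for all $b<b_*$
and $0<\delta<1$,
\be\label{om}
\int_\delta^\pi\frac{\cos\theta}{\xi}\,d\xi\ge
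\omega(\delta):=-\log\bigl(\delta f_{b_*}(1-\delta)\bigr)-\frac12.
\ee
Since $\sum a_n(b_*)\le1$ and $n\delta(1-\delta)^n\le1$, dominated convergence
shows that $\omega(\delta)\to\infty$ as $\delta\to0$.

Suppose now that (\ref{goal}) is false. Then $M(0)=c^2/f_b(1)^3\to0$ as
$b\uparrow b_*$. Given $\delta_0\in(0,1)$, choose $\delta<\delta_0$ such that
\[
\tfrac14\bigl(\omega(\delta)-\log(\pi/\delta_0)\bigr)-\tfrac\pi2\ge1.
\]
Once $M(0)\le\delta$, (\ref{M}) gives $M(\xi)\le4\xi$ for $\xi\ge\delta$. So,
by (\ref{om}),
\be\label{mass}
\int_\delta^{\delta_0}\rho\,d\xi\ge1\qquad\text{for all $b$ close to $b_*$.}
\ee

Recall that there are smooth even functions $\varphi$, equal to $1$ near $0$,
with arbitrarily small support and arbitrarily small
$\int\varphi|D|\varphi$; logarithmic cut-offs will do. Fix $n$. Take such a
function $\varphi$, equal to $1$ for $|\xi|\le\delta_0$, choose $\delta$ as
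above, and take a second such function $\tilde\varphi$ supported in
$|\xi|<\delta$. Then $\chi_1:=\varphi-\tilde\varphi$ vanishes near $0$ and
equals $1$ for $\delta\le|\xi|\le\delta_0$, and we can arrange that
$\int\chi_1|D|\chi_1\le1/n$. Repeating the construction in ever smaller
neighbourhoods of $0$, we obtain $\chi_1,\dots,\chi_n$ with disjoint supports.
For $u=\sum t_i\chi_i$ and $b$ close to $b_*$, (\ref{mass}) and $\rho\ge0$
give
\[
\int_{-\pi}^\pi u\,\mca_bu\,d\xi\le\frac1n\Bigl(\sum|t_i|\Bigr)^2-2\sum t_i^2
\le-\sum t_i^2.
\]
So $\mca_b$ has at least $n$ negative eigenvalues. As $n$ is arbitrary, this
is a contradiction. Thus (\ref{goal}) holds, and Theorem \ref{treg} is proved.
\end{proof}

\begin{proof}[Proof of Theorem \ref{tfold}]
We reduce (\ref{fix}) to a scalar equation, as is customary for finite
positive systems in combinatorics \cite[Chapter VII]{FS}. Put $h_0=1+w$ and
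regard $w$ as an independent variable. As in the proof of Theorem \ref{tpos},
the equations
\be\label{tail}
h_m=\Phi_m(\eps,h),\qquad m\ge1,
\ee
determine a unique formal series $h=\hat h(\eps,w)$, with nonnegative
coefficients. Let
\[
G(\eps,w):=\Phi_0(\eps,\hat h(\eps,w))-1.
\]
Then $G$ is divisible by $\eps$ and $G\ge\frac12\eps(1+w)^2$. The series
$w(\eps):=h_0(\eps)-1$ satisfies
\[
w(\eps)=G(\eps,w(\eps)),\qquad h(\eps)=\hat h(\eps,w(\eps)).
\]
Let $w_*:=w(\eps_*)>0$. Differentiation of the first identity gives
$G_w(\eps,w(\eps))\le1$ for $\eps<\eps_*$. By monotone convergence,
\be\label{Gw}
G_w(\eps_*,w_*)\le1.
\ee

We claim that $\hat h$ converges beyond $(\eps_*,w_*)$. By Theorem \ref{treg}
we may apply Lemma \ref{lloc} to $(K_{b_*},f_{b_*})$. Let $\Psi$ be the
compression of $\Phi'$ there. By (\ref{rec}), $Q_l\ge T^{l-1}h$ and
$Q_1\ge Te^H$ as polynomials in the $h_m$. Hence
\be\label{irr}
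\frac{\partial\Phi_0}{\partial h_l}\ge\eps_*^l\alpha_l>0,\qquad
y_l:=\frac{\partial\Phi_l}{\partial h_0}\ge\frac{\eps_*}{(l+1)!}>0,
\qquad l\ge1.
\ee
By the chain rule, (\ref{Gw}) and the first of these inequalities, the numbers
$v_l:=\partial_w\hat h_l(\eps_*,w_*)$, $l\ge1$, are finite. They satisfy
$v=y+\Psi v$, so that $\sum_k\Psi^ky\le v$. By Lemma \ref{lloc}(b), $I-\Psi$
is invertible.

The Implicit Function Theorem now gives a locally unique holomorphic solution
of (\ref{tail}) in $\mcb_R$, for $(\eps,w)$ near $(\eps_*,w_*)$. By monotone
convergence, $\hat h(t\eps_*,tw_*)\to h(\eps_*)$ in $\mcb_R$ as $t\uparrow1$,
so the two solutions agree at these points for $t<1$ close to $1$. The value
of $\hat h(t\eps_*,tw_*)$ at $p=R$ is therefore a power series in $t$, with
nonnegative coefficients, which converges at $t=1$ and is regular there. By
Pringsheim's theorem it converges for some $t>1$, as claimed.

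If this $t$ is close enough to $1$, then
$(t\eps_*,\hat h(t\eps_*,tw_*))\in\mcu_R$. By (\ref{maj}), $G$ converges for
$|\eps|<t\eps_*$, $|w|<tw_*$. For the same reason, each of the series
(\ref{list}) has the form
\[
Z(\eps)=\hat Z(\eps,w(\eps)),
\]
where $\hat Z$ has nonnegative coefficients and converges in the same bidisc.
Moreover $\hat Z_w(\eps_*,w_*)>0$, by (\ref{mon}), (\ref{Phi}) and (\ref{c2}).

If the inequality (\ref{Gw}) were strict, then $w(\eps)$, and hence $K(\eps)$,
would be regular at $\eps_*$, contrary to Pringsheim's theorem. Therefore
\be\label{char}
G=w_*,\qquad G_w=1,\qquad G_\eps>0,\qquad G_{ww}>0\qquad
\text{at }(\eps_*,w_*).
\ee
By Lemmas \ref{lloc} and \ref{lmon}, the Stokes waves near
$(K_{b_*},f_{b_*})$ correspond exactly to the real solutions of $w=G(\eps,w)$
near $(\eps_*,w_*)$. By (\ref{char}) these form an analytic curve
$\eps=\eps(w)$, with
\[
\eps'(w_*)=0,\qquad\eps''(w_*)=-G_{ww}/G_\eps<0.
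\]
The derivative of $\hat Z(\eps(w),w)$ at $w_*$ is $\hat Z_w>0$. This proves
the statements about the curve.

Finally, we use the theorem on the smooth implicit-function schema
\cite[Theorem VII.3]{FS}. It concerns a series $G$ with nonnegative
coefficients, nonlinear in $w$, with $G(0,0)=0$ and $G_w(0,0)\ne1$, such that
$G=w$ and $G_w=1$ at a positive point $(\eps_*,w_*)$ interior to a bidisc of
convergence. If the solution of $w=G(\eps,w)$, $w(0)=0$, is aperiodic, then it
continues holomorphically to a domain
$\{|\eps|<\eps_1,\ |\arg(\eps-\eps_*)|>\phi\}$, with $\eps_1>\eps_*$ and
$\phi<\pi/2$, in which
\[
w(\eps)=w_*-C(1-\eps/\eps_*)^{1/2}+O(|\eps_*-\eps|),\qquad C>0.
\]
All these hypotheses hold here, aperiodicity because every coefficient of
$w(\eps)$ of positive order is positive. Since $|w(\eps)|\le w_*$ for
$|\eps|\le\eps_*$, the function $Z(\eps)$ has an expansion of the same form in
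a possibly smaller domain of the same type, with
$C_Z=C\hat Z_w(\eps_*,w_*)$. The asymptotic formula for $Z_k$ follows from the
transfer theorem \cite[Theorem VI.4]{FS}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{tmax}]
The positive solutions form a nonempty subset of $\mcc$. This subset is
closed, since each $h_m$ depends continuously on $f$, and it is open by Lemma
\ref{lloc}(d). Hence every wave in $\mcc$ is positive.

Consider a wave in $\mcc$ with $a_1=b$, corresponding to $(\eps,h)$. Since
$1\le h=\Phi(\eps,h)$ and $\Phi$ is increasing on nonnegative series, the
iterates (\ref{iter}), evaluated at $\eps$, satisfy $h^{(k)}\le h$ for all
$k$. Hence the formal solution converges at $\eps$, and
\be\label{min}
h(\eps)\le h.
\ee
In particular $K(\eps)\le\mck(\eps,h)<\infty$, so that $b\le b_*$. The
inequalities for the $a_n$ and for $c$ follow from (\ref{min}), Lagrange's
formula and (\ref{c2}). If the two waves have the same height, then their
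coefficients $\alpha_n$ agree for all odd $n$. Since $\alpha_n$ is strictly
increasing in each of $h_0,\dots,h_{n-2}$, the waves then coincide.

Suppose finally that $b=b_*$, and let $w:=h_0-1\ge w_*$. The same iteration,
with $h_0$ held fixed, gives $\hat h(\eps_*,w)\le h$. Hence
$G(\eps_*,w)\le w$. But $G(\eps_*,\cdot)$ is strictly convex where it is
finite, and by (\ref{char}) it is tangent to the identity at $w_*$. So
$w=w_*$, which means that
\[
\Phi_0(\eps_*,h)=\Phi_0(\eps_*,h(\eps_*)).
\]
By (\ref{min}) and (\ref{irr}), this forces $h=h(\eps_*)$.
\end{proof}

\end{document}
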